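\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem{theorem}    {Theorem}       [section]
\newtheorem{lemma}      [theorem]       {Lemma}
\newtheorem{corollary}  [theorem]       {Corollary}
\newtheorem{proposition}[theorem]       {Proposition}
\newtheorem{definition} [theorem]       {Definition}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\cD{{\mathcal D}}
\def\cM{{\mathcal M}}
\def\cS{{\mathcal S}}
\def\vol{\operatorname{vol}}
\def\Sl{\operatorname{Sl}}
\def\Prob{\operatorname{Prob}}

\begin{document}

\title{Volumes via lattice points: the error term}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

In this paper we determine, up to a power of $\log\log(1/r)$, the error made when the volume of $\Sl_k\R/\Sl_k\Z$ is computed by counting the points of a lattice of spacing $r$. For every $k \ge 2$ the error is
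\[
   O\bigl(r^k \, (\log\log(1/r))^2 \, \log\log\log(1/r)\bigr),
\]
and it is not $o(r^k \log\log(1/r))$; see Corollary \ref{volrate}. Equivalently, the number of subgroups of $\Z^k$ of index at most $x$ is
\begin{equation}\label{intro}
   \frac{\zeta(2)\zeta(3)\cdots\zeta(k)}{k}\, x^k
   + O\bigl(x^{k-1} (\log\log x)^2 \log\log\log x\bigr).
\end{equation}
The upper bound comes from an elementary estimate, Theorem \ref{main}, for sawtooth sums weighted by any multiplicative function of absolute value at most $1$. That estimate also gives the error term $O(x(\log\log x)^2\log\log\log x)$ for the sums $\sum_{n\le x}\sigma(n)$ and $\sum_{n \le x}\varphi(n)$; see Corollary \ref{sigmaphi}.

Gillet and Grayson proved that the lattice point count converges to the volume, and so recovered the classical value of the volume; see \cite[Theorem 3.15 and Corollary 3.16]{GG}. The proof of their Lemma 1.1 gives (\ref{intro}) with the error term $O(x^{k-1}\log x)$. The best error term previously known was $O(x^{k-1}(\log x)^{2/3})$; see formula (9) in the survey \cite{Toth}. It rests on the case $k=2$, that is, on the estimate for $\sum_{n \le x}\sigma(n)$ obtained by Walfisz \cite{Walfisz} in 1963, which is quoted as the current record in the 2026 paper \cite{BD}. For Euler's function the record was $O(x(\log x)^{2/3}(\log\log x)^{1/3})$, due to Liu \cite{Liu}. See also \cite{Petermann} and \cite{Suzuki} for other multiplicative weights. The exponent $2/3$ in all of these results comes from Vinogradov's method for exponential sums, which we don't use.

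Instead we factor the denominator of $x/n$ as $n = mqd$, where $m$ is large, $q$ is prime, and $d$ runs over the divisors of a randomly chosen modulus $P$. Once $y = \lfloor x/m \rfloor$ is fixed modulo $P$, the sum over $d$ depends only on $y$ modulo $q$, and it is large for very few residues. The larger sieve of Gallagher \cite{Gallagher} then says that the numbers $y$ can't crowd into those residues for many $q$. Lemma \ref{larger} is a weighted form of Gallagher's argument. In Lemma \ref{moment} we borrow a device from Karatsuba's work on short Kloosterman sums \cite{Karatsuba}: a congruence between sums of fractions is replaced by an equation, and the equation is controlled by looking at the primes that occur in only one denominator.

The lower bound is not new, and for $k=2$ it follows from \cite{Gronwall}. One expects it to give the true order of the error, and Montgomery \cite{Montgomery} conjectured the corresponding bound $O(x\log\log x)$ for Euler's function. We don't prove that. A factor $\log\log x \, \log\log\log x$ remains, and at the end of Section \ref{sec:factor} we point out where it comes from.

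\section{Counting with sawtooth sums}

Fix $k \ge 2$. Let $a_k(n)$ be the number of subgroups of $\Z^k$ of index $n$, and put
\[
   A_k(x) = \sum_{n \le x} a_k(n), \qquad C_k = \zeta(2)\zeta(3)\cdots\zeta(k)/k .
\]
Counting matrices in Hermite normal form gives the classical identity
\begin{equation}\label{zeta}
   \sum_{n \ge 1} a_k(n) n^{-s} = \zeta(s)\zeta(s-1)\cdots\zeta(s-k+1) \qquad (s > k);
\end{equation}
see \cite[formula (2)]{GG}. In particular, $a_2(n)$ is the sum $\sigma(n)$ of the divisors of $n$.

We write $X \ll Y$ for $X = O(Y)$. Implied constants may depend on $k$ in statements that involve $k$, and otherwise they are absolute.

\begin{definition}
  Let $\psi(u) = u - \lfloor u \rfloor - 1/2$. For a function $f$ on the positive integers, let
  \[
     S_f(x) = \sum_{n \le x} \frac{f(n)}{n}\, \psi\Bigl(\frac{x}{n}\Bigr).
  \]
\end{definition}

When $|f| \le 1$ the trivial bound for $S_f(x)$ is $O(1+\log x)$. The following standard computation shows that our problem is to improve it for the constant function $f=1$.

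\begin{lemma}\label{reduce}
  There are numbers $h(m) \ge 0$, depending on $k$, with $\sum h(m)/m < \infty$, such that for $x \ge 1$
  \[
     A_k(x) = C_k x^k - x^{k-1} \sum_{m \le x} \frac{h(m)}{m} S_1(x/m) + O(x^{k-1}).
  \]
\end{lemma}

\begin{proof}
  Define $h$ by $\sum h(m)m^{-s} = \zeta(s+1)\cdots\zeta(s+k-2)$, where the product is $1$ if $k=2$. The series converges at $s=1$. Let $g(t) = \sum_{m \mid t} h(m)$. Then $\sum g(t)/t^2 = kC_k$ and $\sum_{t \le x} g(t) \ll x$, so partial summation gives $\sum_{t > x} g(t)/t^2 \ll 1/x$. By (\ref{zeta}),
  \begin{equation}\label{conv}
     a_k(n) = \sum_{dt = n} d^{k-1} t^{k-2} g(t).
  \end{equation}
  From $\sum_{d \le N} d^{k-1} = N^k/k + N^{k-1}/2 + O(N^{k-2})$, with $N = \lfloor u \rfloor$, we get
  \begin{equation}\label{powersum}
     \sum_{d \le u} d^{k-1} = u^k/k - \psi(u) u^{k-1} + O(u^{k-2}) \qquad (u \ge 1).
  \end{equation}
  Summing (\ref{conv}) over $n \le x$ and taking $u = x/t$, we find that
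  \begin{equation*}
   \begin{split}
     A_k(x) &= \frac{x^k}{k} \sum_{t \le x} \frac{g(t)}{t^2} - x^{k-1} S_g(x)
               + O\Bigl(x^{k-2} \sum_{t \le x} g(t)\Bigr) \\
            &= C_k x^k - x^{k-1} S_g(x) + O(x^{k-1}).
   \end{split}
  \end{equation*}
  Now insert the definition of $g$ in $S_g(x)$.
\end{proof}

The jumps of $A_k$ limit what can be hoped for.

\begin{lemma}\label{lower}
  $\displaystyle \limsup_{x \to \infty} \frac{|A_k(x) - C_k x^k|}{x^{k-1}\log\log x} \ge \frac12$.
\end{lemma}

\begin{proof}
  Let $n = j!$ with $j \to \infty$. Since $g \ge 1$, formula (\ref{conv}) gives
  \[
     a_k(n) \ge n^{k-1}\sum_{t \le j} 1/t = (1+o(1))\, n^{k-1}\log\log n .
  \]
  The function $A_k(x) - C_kx^k$ jumps by $a_k(n)$ at $x=n$, so one of its one-sided limits there has absolute value at least $a_k(n)/2$.
\end{proof}

\section{Volumes}

We use the notation of \cite[Section 2]{GG}. Let $I = [0,1]$. Siegel's Haar measure $\mu_\infty$ assigns to a Borel set $E \subseteq \Sl_k\R$ the Euclidean volume of the cone $I \cdot E \subseteq M_k\R$. Let $F$ be the fundamental domain for the right action of $\Sl_k\Z$ obtained by taking from each orbit the matrix nearest to the identity, or the lexicographically first one if there are several. For $r>0$ the lattice point approximation to the volume of $I \cdot F$ is
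\[
   N_r(I \cdot F) = r^{k^2} \cdot \#(I \cdot F \cap r M_k\Z).
\]
The result we are going to sharpen, \cite[Theorem 3.15 and Corollary 3.16]{GG}, states that
\begin{equation}\label{GGthm}
   \mu_\infty(\Sl_k\R/\Sl_k\Z) = \vol(I \cdot F) = \lim_{r \to 0} N_r(I \cdot F) = C_k .
\end{equation}

\begin{lemma}\label{dictionary}
  If $x = r^{-k}$, then
  \[
     N_r(I \cdot F) - \mu_\infty(\Sl_k\R/\Sl_k\Z) = x^{-k}\bigl(A_k(x) - C_kx^k + 1\bigr).
  \]
\end{lemma}

\begin{proof}
  The integer points of $r^{-1} \cdot I \cdot F$ are the zero matrix and one member of each $\Sl_k\Z$-orbit of integer matrices with determinant in $(0,x]$. Sending a matrix to the group generated by its columns identifies those orbits with the subgroups of $\Z^k$ of index at most $x$. Hence $N_r(I \cdot F) = x^{-k}(1 + A_k(x))$, and we subtract (\ref{GGthm}).
\end{proof}

\section{The larger sieve}\label{sec:sieve}

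In this section we bound the part of a sawtooth sum in which the denominators have a convenient factorization $mqd$. Here, and in the next section through Proposition \ref{block}, $x$ exceeds a large absolute constant, $\ell$ is the least even integer with $\ell \ge \log\log x$, and
\[
   z = \ell^{16\ell}.
\]
The letters $p$ and $q$ denote primes, and $e(u) = e^{2\pi i u}$. The point of these choices is that
\begin{equation}\label{choices}
   \log x \le e^\ell, \qquad \text{and} \qquad (\log Q)^{8\ell} \le Q \quad \text{for all } Q \ge z.
\end{equation}
(The second inequality holds at $Q=z$ because $16\ell\log\ell \le \ell^2$, and it persists because $\log Q/\log\log Q$ increases.) The standard estimates we need are collected in the appendix. One that we use repeatedly is $\sum_{Q<q\le Q^2} 1/q \le 1$ for $Q \ge z$.

The first lemma compares an arbitrary well spread measure on $[0,x]$ with the uniform measure modulo $q$. The comparison costs a factor $\log x$, which is harmless once we take an $\ell$-th root.

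\begin{lemma}\label{larger}
  Let $Q \ge z$. Let $\nu$ be a nonnegative function on the integers in $[0,x]$ with sum $M>0$, and assume $\nu(j) \le M/Q^2$ for all $j$. For each prime $q \in (Q,Q^2]$ let $G_q$ be a nonnegative function on $\Z$ of period $q$. Then
  \[
     \sum_{Q<q\le Q^2} \frac1q \sum_j \nu(j) G_q(j)
     \le 3M \Bigl( \sum_{Q<q\le Q^2} \frac1{q^2} \sum_{a \bmod q} G_q(a)^\ell \Bigr)^{1/\ell}.
  \]
\end{lemma}

\begin{proof}
  We may assume $M=1$. Let $\nu_q(a)$ be the sum of $\nu(j)$ over $j \equiv a \pmod q$. A nonzero integer of absolute value at most $x$ has at most $\log x$ prime factors larger than $Q$, so
  \[
     \sum_{q,a} \nu_q(a)^2
     = \sum_{j,j'} \nu(j)\nu(j')\, \#\{q \in (Q,Q^2] : q \mid j-j'\}
     \le Q^2 \sum_j \nu(j)^2 + \log x,
  \]
  and this is at most $1 + e^\ell \le 3^\ell$. The numbers $\nu_q(a)/q$ have sum at most $1$. H\"older's inequality followed by Cauchy's inequality therefore gives
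  \begin{equation*}
   \begin{split}
     \sum_{q,a} \frac{\nu_q(a)}{q} G_q(a)
     &\le \Bigl( \sum_{q,a} \nu_q(a) \frac{G_q(a)^{\ell/2}}{q} \Bigr)^{2/\ell} \\
     &\le \Bigl( \sum_{q,a} \nu_q(a)^2 \Bigr)^{1/\ell}
          \Bigl( \sum_{q,a} \frac{G_q(a)^\ell}{q^2} \Bigr)^{1/\ell},
   \end{split}
  \end{equation*}
  and the result follows.
\end{proof}

For the rest of this section we fix real numbers $V$, $Q$, $R$ with
\begin{equation}\label{VQR}
   z \le V \le Q, \qquad Q^2 \le R, \qquad V^{6\ell} \le R, \qquad R^{20} \le x.
\end{equation}
Let $\cD_V$ be the set of squarefree positive integers, including $1$, whose prime factors all lie in $(\ell,V]$. We would like to fix an integer modulo every $d \in \cD_V$ at once, but the least common multiple is too large. We work with a random sample instead.

\begin{definition}
  For $\ell < p \le V$ and $d \in \cD_V$ let
  \[
     b_p = \max\Bigl( \frac1p,\ \frac1\ell \sqrt{\frac{\log p}{\log V}} \Bigr),
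     \qquad b_d = \prod_{p \mid d} b_p .
  \]
  Select the primes $p \in (\ell,V]$ independently, each with probability $1/(pb_p)$. The {\sl random modulus} $P$ is the product of the selected primes.
\end{definition}

We write $\E$ for the expectation over $P$. The bound $\sum_{p \le V} \sqrt{\log p}/p \le 3\sqrt{\log V}$ of Lemma \ref{mertens}, together with $\sum_{p>\ell}p^{-2} \le 1/\ell$, shows that
\begin{equation}\label{bp}
   \frac1p \le b_p \le \frac1\ell, \qquad
   \sum_{\ell<p\le V} \frac{b_p}{p} \le \frac4\ell, \qquad
   \E \log P \le 3\ell\log V \le \frac12 \log R .
\end{equation}

\begin{lemma}\label{sample}
  For $d \in \cD_V$ with $d \le R$, the probability $\pi_d$ that $d \mid P$ and $P \le R^2$ is at least $1/(2db_d)$.
\end{lemma}

\begin{proof}
  We have $\Prob(d \mid P) = 1/(db_d)$. Given that $d$ divides $P$, the expectation of $\log(P/d)$ is at most $\frac12\log R$, by independence and (\ref{bp}). By Markov's inequality, $P/d \le R$ with conditional probability at least $1/2$.
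\end{proof}

For real $H>0$ we denote the partial sums of the Fourier series of $\psi$ by
\[
   \psi_H(u) = -\sum_{0<|h|\le H} \frac{e(hu)}{2\pi i h}.
\]
They are real, and $|\psi_H| \le 1$ by Lemma \ref{fourier}.

\begin{lemma}\label{moment}
  There is a function $W \ge 0$ on $\cD_V$ with $\E\, W(P) \le e^{9\ell}$ that has the following property. Suppose $P \in \cD_V$, $P \le R^2$, and $\alpha \in \R$. For each prime $q \in (Q,Q^2]$ let
  \[
     \Phi_q(u) = \sum_{d \mid P} c_{q,d}\, \psi_{(qd)^2}(u/d),
  \]
  where the $c_{q,d}$ are any complex numbers with $|c_{q,d}| \le b_d$. Then
  \begin{equation}\label{momentbound}
     \sum_{Q<q\le Q^2} \frac1{q^2} \sum_{j \bmod q}
       \Bigl| \Phi_q\Bigl(\frac{\alpha+jP}{q}\Bigr) \Bigr|^\ell \le W(P).
  \end{equation}
\end{lemma}

\begin{proof}
  The inner sum makes sense because $\Phi_q$ has period $P$. Expand $|\Phi_q|^\ell = \Phi_q^{\ell/2}\,\overline{\Phi}_q^{\,\ell/2}$ as a sum over divisors $d_1,\dots,d_\ell$ of $P$ and integers $h_1,\dots,h_\ell$ with $0<|h_i| \le H_i = (qd_i)^2$. Each term is a constant of absolute value at most $\prod_i b_{d_i}/(2\pi|h_i|)$ times $e(uD/P)$, where $D$ is the integer
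  \[
     D = \sum_{i=1}^\ell h_i P/d_i .
  \]
  Putting $u = (\alpha+jP)/q$ and averaging over $j$ modulo $q$ removes the terms with $q \nmid D$.

  First consider the terms with $D=0$. Fix $q$ and $d_1,\dots,d_\ell$, and let $g_i$ be the product of the primes that divide $d_i$ and no $d_{i'}$ with $i' \ne i$. Since $P$ is squarefree, such a prime divides every $P/d_{i'}$ with $i' \ne i$, but not $P/d_i$. Thus $D=0$ forces $g_i \mid h_i$. The part of $\psi_{H_i}(u/d_i)$ in which $g_i \mid h_i$ is $g_i^{-1}\psi_{H_i/g_i}(g_iu/d_i)$. Apart from the coefficients $c_{q,d_i}$ and their conjugates, the terms with $D=0$ therefore add up to
  \[
     \frac1P \int_0^P \prod_{i=1}^\ell \frac1{g_i}\, \psi_{H_i/g_i}\Bigl(\frac{g_iu}{d_i}\Bigr)\, du,
  \]
  whose absolute value is at most $\prod_i 1/g_i$. So the contribution of $D=0$ to (\ref{momentbound}) is at most
  \[
     \sum_{d_1,\dots,d_\ell \mid P} \ \prod_{i=1}^\ell \frac{b_{d_i}}{g_i}
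     = \prod_{p \mid P} \Bigl( (1+b_p)^\ell - \ell b_p + \frac{\ell b_p}{p} \Bigr).
  \]
  To check the equality, choose for each $p \mid P$ the set of indices $i$ with $p \mid d_i$. A set of size $t$ contributes $b_p^t$, except that a set of size $1$ contributes $b_p/p$. Now $\ell b_p \le 1$ implies $(1+b_p)^\ell \le 1 + \ell b_p + \ell^2b_p^2$, and $1/p \le b_p$, so the product is at most
  \[
     W_0(P) = \prod_{p \mid P} (1 + 2\ell^2b_p^2).
  \]
  By independence and (\ref{bp}),
  \[
     \E\, W_0(P) = \prod_{\ell<p\le V} (1 + 2\ell^2b_p/p) \le e^{8\ell}.
  \]

  Next consider the terms with $D \ne 0$. We take absolute values, enlarge the range of $h_i$ to $|h_i| \le Q^4d_i^2$ so that it doesn't depend on $q$, and sum over $q$ first. We have $|D| \le \ell Q^4P^2 \le \ell R^6 \le x$, so the sum of $1/q$ over the primes $q>Q$ dividing $D$ is at most $(\log x)/Q$. If $d \mid P$ has $\omega$ prime factors, then $d \le Q^\omega$, and hence
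  \[
     \sum_{0<|h|\le Q^4d^2} \frac1{2\pi|h|} \le \frac{(5+2\omega)\log Q}{\pi} \le 2^{\omega+1}\log Q .
  \]
  The contribution of $D \ne 0$ to (\ref{momentbound}) is therefore at most
  \[
     W_1(P) = \frac{\log x}{Q}\, (2\log Q)^\ell \prod_{p \mid P} (1+2b_p)^\ell .
  \]
  Since $e^{2t} \le 1+7t$ for $0 \le t \le 1$, we have $(1+2b_p)^\ell \le 1 + 7\ell b_p$. Thus
  \begin{equation*}
   \begin{split}
     \E\, W_1(P)
       &\le \frac{\log x}{Q}\, (2\log Q)^\ell \prod_{\ell<p\le V} (1+7\ell/p) \\
       &\le \frac{\log x}{Q}\, 2^\ell (\log Q)^{8\ell} \qquad \text{[by Lemma \ref{mertens}]} \\
       &\le (2e)^\ell \qquad \text{[by (\ref{choices})].}
   \end{split}
  \end{equation*}
  We take $W = W_0 + W_1$.
\end{proof}

Now we combine the three lemmas. The result says that the sum over $d$ below is bounded on average, although the trivial estimate for it is only $O(\log V/\log\ell)$.

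\begin{proposition}\label{trilinear}
  Assume (\ref{VQR}). Let $J$ be an interval, let $\cM$ be any set of integers in $[R^{10}, x/R^{10}]$, and let $f$ be any function with $|f| \le 1$. Put
  \[
     T(m,q) = \sum_{\substack{d \in \cD_V,\ d \le R \\ mqd \in J}}
               \frac{f(d)}{d}\, \psi\Bigl(\frac{x}{mqd}\Bigr).
  \]
  Then
  \[
     \sum_{m \in \cM} \ \sum_{Q<q\le Q^2} \frac{|T(m,q)|}{mq} \ll 1 + \sum_{m \in \cM} \frac1m .
  \]
\end{proposition}

\begin{proof}
  Let $y_m = \lfloor x/m \rfloor$, and let $t$ be a positive integer. On the interval $[y_m,y_m+1)$ the function $u \mapsto \psi(u/t)$ is linear with slope $1/t$. Moreover, $(y_m+\frac12)/t$ is at distance at least $1/(2t)$ from $\Z$. So Lemma \ref{fourier} gives
  \[
     \psi\Bigl(\frac{x}{mt}\Bigr) = \psi_{t^2}\Bigl(\frac{y_m+\frac12}{t}\Bigr) + O(1/t).
  \]
  We use this with $t = qd$, which changes $T(m,q)$ by $O(\sum_d d^{-2}) = O(1)$. For $d \in \cD_V$ with $d \le R$ put $c_d = f(d)/(2d\pi_d)$, so that $|c_d| \le b_d$ by Lemma \ref{sample}. For $P \le R^2$ let
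  \[
     T_P(m,q) = \sum_{\substack{d \mid P,\ d \le R \\ mqd \in J}}
        c_d\, \psi_{(qd)^2}\Bigl(\frac{y_m+\frac12}{qd}\Bigr),
  \]
  and for $P > R^2$ let $T_P(m,q)=0$. By the definition of $\pi_d$,
  \[
     T(m,q) = 2\, \E\, T_P(m,q) + O(1).
  \]
  We also have $\E\bigl(W(P)^{1/\ell}\bigr) \le (\E\, W(P))^{1/\ell} \le e^9$. It is therefore enough to prove, for each fixed $P \le R^2$, that
  \begin{equation}\label{fixedP}
     \sum_{m \in \cM} \ \sum_{Q<q\le Q^2} \frac{|T_P(m,q)|}{mq}
       \le 1 + 3\,W(P)^{1/\ell} \sum_{m \in \cM} \frac1m .
  \end{equation}

  Divide $\cM$ into classes according to the residue of $y_m$ modulo $P$ and the set
  \[
     K_m = \{ t \in \Z : 1 \le t \le R^2,\ mt \in J \}.
  \]
  The classes don't depend on $q$. Since $K_m$ consists of consecutive integers, there are at most $R^4$ possibilities for it, and so at most $R^6$ classes. The {\sl mass} of a class is the sum of $1/m$ over its members. The classes of mass less than $3R^{-9}$ contribute at most $3R^{-2} \le 1$ to (\ref{fixedP}), because $|T_P(m,q)| \le R$.

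  Consider a class of mass $M \ge 3R^{-9}$, with residue $a \in [0,P)$ and set $K$. For $m$ in this class write $y_m = a + j_mP$, so that $0 \le j_m \le x$. Let $\nu(j)$ be the sum of $1/m$ over the members with $j_m = j$. Those members have a common value $y_m = y \ge R^{10}-1$, lie in $(x/(y+1), x/y]$, and are at least $R^{10}$. Hence
  \[
     \nu(j) \le R^{-10} + \log(1+1/y) \le 3R^{-10} \le M/Q^2 .
  \]
  Let $c_{q,d} = c_d$ if $d \le R$ and $qd \in K$, and let $c_{q,d} = 0$ otherwise. Since $d \le R$ implies $qd \le R^2$, every $m$ in the class satisfies
  \[
     |T_P(m,q)| = G_q(j_m), \qquad \text{where} \qquad
     G_q(j) = \Bigl| \Phi_q\Bigl(\frac{a+\frac12+jP}{q}\Bigr) \Bigr|
  \]
  and $\Phi_q$ is as in Lemma \ref{moment}. The function $G_q$ has period $q$. By Lemmas \ref{larger} and \ref{moment}, the class contributes at most $3M\,W(P)^{1/\ell}$. Adding over the classes proves (\ref{fixedP}).
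\end{proof}

\section{Factoring the denominators}\label{sec:factor}

To apply Proposition \ref{trilinear} we must write most integers as $mqd$ in such a way that $d$ varies freely and the sum of the numbers $1/m$ is small. For $j \ge 0$ let $Q_j = z^{2^j}$, so that $Q_{j+1} = Q_j^2$. Let $w$ be the least integer with $2^w \ge 6\ell$.

\begin{proposition}\label{block}
  Let $f$ be completely multiplicative with $|f| \le 1$. Let $R = Q_i$, where $i \ge w$. Let $J$ be an interval contained both in $[R^{16}, x/R^{16}]$ and in $[B, BR^{16}]$ for some $B>0$. Then
  \[
     \sum_{n \in J} \frac{f(n)}{n}\, \psi\Bigl(\frac xn\Bigr) \ll \ell\log\ell .
  \]
\end{proposition}

\begin{proof}
  We may assume $J$ is nonempty, so $R^{32} \le x$. Then $2^i \le \log x$, and hence $i \le 2\ell$. Put $i_0 = i-w$, and list the integers $j$ with $0 \le j<i$ in the order
  \[
     i_0,\ i_0+1,\ \dots,\ i-1,\quad i_0-1,\ i_0-2,\ \dots,\ 0 .
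  \]
  The {\sl type} of a positive integer $n$ is the first $j$ in the list for which $n$ has a prime factor in $(Q_j,Q_{j+1}]$. An integer with no type has no prime factor in $(z,R]$. By Lemmas \ref{sieve} and \ref{mertens}, the reciprocals of such integers in $J$ have sum $O(\log z) = O(\ell\log\ell)$, so we may discard them.

  Fix $j$, and let $Q = Q_j$ and $V = Q_{\min(j,i_0)}$. Then (\ref{VQR}) holds, since $Q_{i_0}^{2^w} = R$. For $n$ of type $j$, let $q$ be its least prime factor in $(Q,Q^2]$, let $d$ be the product of the primes in $(\ell,V]$ that have odd exponent in $n$, and let $m = n/(qd)$. Call a pair $(m,q)$ {\sl admissible} if
  \begin{enumerate}
    \item[(a)] $mq$ has type $j$, and $q$ is its least prime factor in $(Q,Q^2]$; and
    \item[(b)] every prime in $(\ell,V]$ has even exponent, possibly $0$, in $m$.
  \end{enumerate}
  Every index that precedes $j$ in the list is at least $\min(j,i_0)$, so the prime factors up to $V$ have no influence on whether an integer has type $j$, or on the choice of $q$. It follows that $n \mapsto ((m,q),d)$ is a bijection from the integers of type $j$ onto the product of the set of admissible pairs with $\cD_V$.

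  The terms with $d>R$ are negligible, by Rankin's trick. Indeed, their reciprocals have sum at most
  \[
     (1+\log x) \sum_{d \in \cD_V} \frac1d \Bigl(\frac dR\Bigr)^{1/\log V}
     \le 2e^{\ell} e^{-6\ell} \prod_{\ell<p\le V} \Bigl(1+\frac ep\Bigr)
     \le 2e^{-5\ell} (\log V)^{3} \le 1 .
  \]
  If $d \le R$ and $mqd \in J$, then $m$ lies in $[R^{10}, x/R^{10}]$ and in $[B/R^2, BR^{16}]$. Let $\cM_j$ be the set of $m$ that lie in both of these intervals and belong to some admissible pair. Using $f(mqd) = f(mq)f(d)$ and Proposition \ref{trilinear}, we see that the integers of type $j$ contribute
  \begin{equation}\label{typej}
     \ll 1 + \sum_{m \in \cM_j} \ \sum_{Q<q\le Q^2} \frac{|T(m,q)|}{mq}
     \ll 1 + \sum_{m \in \cM_j} \frac1m .
  \end{equation}

  We estimate the last sum with Lemmas \ref{sieve} and \ref{mertens}. If $j \ge i_0$, then a member of $\cM_j$ has no prime factor in $(Q_{i_0},Q_j]$, so every prime in $(\ell,Q_j]$ has even exponent in it. Hence
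  \[
     \sum_{m \in \cM_j} \frac1m \ll \log R \cdot \frac{\log\ell}{\log Q_j} = 2^{i-j}\log\ell .
  \]
  The sum over $i_0 \le j<i$ is $O(2^w\log\ell) = O(\ell\log\ell)$. If $j<i_0$, then a member of $\cM_j$ has no prime factor in $(Q_{j+1},R]$, and every prime in $(\ell,Q_j]$ has even exponent in it. Hence
  \[
     \sum_{m \in \cM_j} \frac1m
       \ll \log R \cdot \frac{\log\ell}{\log Q_j} \cdot \frac{\log Q_{j+1}}{\log R} = 2\log\ell .
  \]
  There are at most $2\ell$ types, so adding (\ref{typej}) over $j$ gives the result.
\end{proof}

\begin{theorem}\label{main}
  If $f$ is multiplicative with $|f| \le 1$, and $x \ge 100$, then
  \[
     \sum_{n \le x} \frac{f(n)}{n}\, \psi\Bigl(\frac xn\Bigr) \ll (\log\log x)^2 \log\log\log x ,
  \]
  with an absolute implied constant.
\end{theorem}

\begin{proof}
  Suppose first that $f$ is completely multiplicative. We may assume $x$ is large. The integers $n \le x$ with $\min(n,x/n) \le Q_w^{16}$ contribute
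  \[
     \ll \log Q_w = 2^w\log z \ll \ell^2\log\ell .
  \]
  Every other $n \le x$ satisfies $Q_i^{16} < \min(n,x/n) \le Q_i^{32}$ for exactly one $i$, and $w \le i \le 2\ell$. For a given $i$, the solutions with $n \le \sqrt x$ and those with $n > \sqrt x$ form two intervals, and Proposition \ref{block} applies to each. Thus $S_f(x) \ll \ell^2\log\ell$, as required.

  In general, let $f_1$ be the completely multiplicative function that agrees with $f$ at the primes. Then $f$ is the Dirichlet convolution of $f_1$ with the multiplicative function $f_2$ given by $f_2(p^a) = f(p^a) - f(p)f(p^{a-1})$. Since $f_2(p) = 0$ and $|f_2(p^a)| \le 2$, we have $\sum |f_2(m)|/m \ll 1$. The result now follows from the identity
  \[
     S_f(x) = \sum_{m \le x} \frac{f_2(m)}{m}\, S_{f_1}(x/m),
  \]
  because our bound increases with $x$, and $S_{f_1}(u) \ll 1$ for $u<100$.
\end{proof}

\begin{corollary}\label{count}
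  For $k \ge 2$ and $x \ge 100$,
  \[
     \#\{ H \subseteq \Z^k \mid [\Z^k:H] \le x \}
       = C_k x^k + O\bigl(x^{k-1}(\log\log x)^2\log\log\log x\bigr).
  \]
\end{corollary}

\begin{proof}
  The theorem bounds $S_1(x/m)$ uniformly for $m \le x$. Apply Lemma \ref{reduce}.
\end{proof}

\begin{corollary}\label{volrate}
  For $k \ge 2$ and $0 < r \le 1/100$,
  \[
     N_r(I \cdot F) = \mu_\infty(\Sl_k\R/\Sl_k\Z)
        + O\bigl(r^k (\log\log(1/r))^2 \log\log\log(1/r)\bigr).
  \]
  On the other hand,
  \[
     \limsup_{r \to 0} \frac{|N_r(I \cdot F) - \mu_\infty(\Sl_k\R/\Sl_k\Z)|}{r^k\log\log(1/r)} \ge \frac12 .
  \]
\end{corollary}

\begin{proof}
  Use Lemma \ref{dictionary} to translate Corollary \ref{count} and Lemma \ref{lower}.
\end{proof}

\begin{corollary}\label{sigmaphi}
  For $x \ge 100$ the following estimates hold.
  \begin{align*}
     \sum_{n \le x} \sigma(n) &= \frac{\pi^2}{12}x^2 + O\bigl(x(\log\log x)^2\log\log\log x\bigr) \\
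     \sum_{n \le x} \varphi(n) &= \frac{3}{\pi^2}x^2 + O\bigl(x(\log\log x)^2\log\log\log x\bigr)
  \end{align*}
\end{corollary}

\begin{proof}
  The first is the case $k=2$ of Corollary \ref{count}. For the second, let $\mu$ be the M\"obius function. By (\ref{powersum}),
  \[
     \sum_{n \le x} \varphi(n) = \sum_{t \le x} \mu(t) \sum_{d \le x/t} d
       = \frac{3}{\pi^2}x^2 - xS_\mu(x) + O(x),
  \]
  and we apply the theorem with $f = \mu$.
\end{proof}

Here is why the argument stops short of the expected bound $O(\log\log x)$ for $S_1(x)$ and $S_\mu(x)$. All of the cancellation comes from the sum over $d$, and nothing is gained on the terms with $d=1$. In particular, nothing is gained on the integers $n = tpp'$ with $t \le \ell$ and with primes $z<p<p' \le x^{1/3}$. The sum of their reciprocals already has order $\ell^2\log\ell$. To go further along these lines one would need cancellation in $\psi(x/(tpp'))$ as the two primes vary, for primes too small for Vinogradov's method, and we have no such estimate.

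\appendix

\section{Standard estimates}

\begin{lemma}\label{fourier}
  For all $H>0$ and $u \in \R$ we have $|\psi_H(u)| \le 1$. If $H \ge 1$ and $u$ is at distance $\delta>0$ from $\Z$, then $\psi(u) = \psi_H(u) + O(1/(H\delta))$.
\end{lemma}

\begin{proof}
  If $H<1$ or $u \in \Z$, then $\psi_H(u) = 0$. Otherwise we may replace $H$ by $\lfloor H \rfloor$, and both statements follow from the inequality
  \[
     |\psi(u) - \psi_H(u)| \le \min\Bigl( \frac12,\ \frac1{(2H+1)\pi|\sin\pi u|} \Bigr)
  \]
  of \cite[Lemma D.1]{MV}.
\end{proof}

\begin{lemma}\label{mertens}
  For $2 \le X \le Y$ we have $\prod_{X<p\le Y}(1-1/p) \ll \log X/\log Y$. If $X$ is sufficiently large and $Y \ge X$, then the following inequalities hold.
  \begin{align*}
     \sum_{Y<p\le Y^2} \frac1p &\le 1
       & \sum_{X<p\le Y} \frac1p &\le \log\log Y \\
     \sum_{p \le Y} \frac{\sqrt{\log p}}{p} &\le 3\sqrt{\log Y}
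       & \sum_{p \le Y} \frac{\log p}{p-1} &\le 2\log Y
  \end{align*}
\end{lemma}

\begin{proof}
  These follow from the estimates of Mertens \cite[Theorem 2.7]{MV}, namely $\sum_{p \le Y} (\log p)/p = \log Y + O(1)$ and $\sum_{p \le Y} 1/p = \log\log Y + c + O(1/\log Y)$ for a constant $c$. For the sum with the square root, partial summation gives $(2+o(1))\sqrt{\log Y}$.
\end{proof}

The last lemma is an upper bound sieve. With the weight $1/m$ it has a short proof.

\begin{lemma}\label{sieve}
  Let $R$ be sufficiently large, let $\cS$ be a set of primes not exceeding $R$, and let $B>0$. Let $\cM$ be the set of integers in $[B,BR^{18}]$ in which every prime of $\cS$ has even exponent, possibly $0$. Then
  \[
     \sum_{m \in \cM} \frac1m \ll \log R \prod_{p \in \cS} \Bigl(1-\frac1p\Bigr).
  \]
\end{lemma}

\begin{proof}
  Each $m \in \cM$ is a square $t^2$ times an integer with no prime factor in $\cS$. Since $B$ is arbitrary and $\sum t^{-2}$ converges, it is enough to treat those $m$ with no prime factor in $\cS$.

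  Let $\Delta = \prod_{p \in \cS}(1-1/p)$. The weights $\Delta/a$ define a probability measure on the positive integers $a$ composed of primes in $\cS$. The mean of $\log a$ is $\sum_{p \in \cS} (\log p)/(p-1) \le 2\log R$. By Markov's inequality, the sum of $1/a$ over those $a \le R^4$ is at least $1/(2\Delta)$. The products $am$ with $a \le R^4$ are distinct and lie in $[B,BR^{22}]$, so
  \[
     \frac1{2\Delta} \sum_m \frac1m \le \sum_{B \le n \le BR^{22}} \frac1n \le 1 + 22\log R. \qedhere
  \]
\end{proof}

\end{document}
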